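\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\begin{abstract}
We show that the real-valued Eisenstein series of frequency $T$ on any Bianchi orbifold have $\asymp T^3$ nodal domains in each fixed ball. This is the order of Courant's upper bound. The corresponding statement is proved for the modular surface and for arithmetic quotients of arbitrarily large dimension. All cases follow from a universality theorem: at the scale of the wavelength, the Eisenstein series imitates any prescribed solution of the Helmholtz equation around a positive proportion of points.
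\end{abstract}

\title{Nodal domains of Eisenstein series on hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and statement of results}

By Courant's theorem and Weyl's law, a real Laplace eigenfunction of frequency $T$ on a compact $n$-dimensional manifold has $O(T^n)$ nodal domains. There is no general bound from below. The count stays bounded along some sequences of spherical harmonics \cite{Lewy}, and along almost all eigenfunctions of certain three-manifolds \cite{JZ}. For chaotic surfaces, Bogomolny and Schmit \cite{BS} conjectured that Courant's order is attained. Berry's random wave model \cite{Berry} and the work of Nazarov and Sodin \cite{NS1,NS2} lead to the same prediction in every dimension.

On hyperbolic surfaces, lower bounds have been obtained by counting sign changes along the fixed geodesic of a reflection. This method is due to Ghosh, Reznikov and Sarnak \cite{GRS}; see also Jang and Jung \cite{JJ}. For the Eisenstein series on the modular surface, Jung and Young \cite{JY} found $\gg T^{\nu}$ nodal domains meeting a fixed segment, for every $\nu<1/51$. Zenz \cite{Zenz} extended the range to $\nu<1/3$, and Kelmer, Kontorovich and Lutsko \cite{KKL} reached $\nu<1$ for a set of $T$ of full density. A segment is only $O(T)$ wavelengths long, so the method cannot approach the order $T^2$. In dimension three or more, sign changes along a curve do not force nodal domains at all.

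Here we obtain the conjectured order for Eisenstein series, by an argument that uses no reflection and works in any dimension. Let $\HH$ be hyperbolic $n$-space, and put $\rho=(n-1)/2$. We consider $\X=\Gamma\backslash\HH$ in the following cases:
\begin{enumerate}
\item[(a)] $n=3$ and $\Gamma=PSL_2(\mathcal O_K)$, where $K$ is any imaginary quadratic field;
\item[(b)] $n=2$ and $\Gamma=PSL_2(\Z)$;
\item[(c)] $n=9,17,25,\dots$, and $\Gamma$ is the group of automorphisms of the even unimodular lattice of signature $(n,1)$ that preserve $\HH$.
\end{enumerate}
Let $E_T$ be any nonzero real-valued linear combination of the Eisenstein series on $\X$ with eigenvalue $\rho^2+T^2$. In case (c) we require it to be a multiple of the series formed from all primitive isotropic vectors.

\begin{theorem}\label{thm:nodal}
Let $U\subset\X$ be nonempty, open and relatively compact. For all sufficiently large $T$, the number of nodal domains of $E_T$ contained in $U$ is $\asymp_U T^n$.
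\end{theorem}

The proof also allows us to prescribe the shape of the domains.

\begin{corollary}\label{cor:top}
Let $\Sigma\subset\R^n$ be a closed connected smooth hypersurface. For all sufficiently large $T$, the zero set of $E_T$ has $\gg_{U,\Sigma}T^n$ components in $U$, each lying in a ball of radius $O(1/T)$ and isotopic there to a rescaled copy of $\Sigma$. In particular, on a Bianchi orbifold there are $\gg T^3$ nodal tori of each knot type.
\end{corollary}

\begin{remark}
The closest earlier result that we know is due to Ingremeau \cite{Ing}. He obtained Courant's order for sums of two distorted plane waves on certain surfaces of infinite area. In that setting, as in the work of Jakobson and Naud \cite{JN}, the eigenfunction is an absolutely convergent sum of plane waves. In finite volume, any bounded number of plane waves carries a negligible part of the mass.

We do not prove an asymptotic formula for the nodal count, and our method says nothing about cusp forms.
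\end{remark}

\section{Random waves and domain-detecting weights}

This section explains the ideas and their origins. The proofs do not depend on it.

\subsection{Background on random waves}
Magnified by the factor $T$ around a random point, an eigenfunction becomes a random solution of the Helmholtz equation $\nabla^2F+F=0$ on $\R^n$. Berry's conjecture is that this solution is Gaussian. To find nodal domains one needs less. The radial solution is positive at the origin and negative on a sphere, so every function close to a positive multiple of it has a bounded nodal domain. It is enough that this happens with positive probability. This is the barrier argument of Nazarov and Sodin \cite{NS1}. The use of a random base point to study nodal domains of deterministic eigenfunctions goes back to Bourgain \cite{Bourgain}.

\subsection{Detecting nodal domains}
The Eisenstein series is close in $L^2$ to a sum of plane waves, one for each cusp point of denominator at most $T$. After normalization, those with denominator between $T^a$ and $T^b$ have total variance $b-a$. One cannot expect to compute many moments of the whole sum. But the waves with denominator between $T^{\eta/2}$ and $T^{\eta}$ should have $k$ Gaussian moments as long as $k\eta$ is small. A polynomial weight of degree $k$ then moves their sum by $\sqrt{k\eta}$ in any chosen direction.

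This displacement is small. However, we may use all the ranges $\eta_j=2^{-j}$ together. The total displacement is $\sum_j\sqrt{k_j\eta_j}$, and this can diverge while $\sum_jk_j\eta_j$ stays small. If the weight does not enlarge the mean square of the remaining waves, the barrier must appear. The weight is a resonator in the sense of Soundararajan \cite{Sound}, and its division into ranges recalls Harper's treatment of moments of the zeta function \cite{Harper}.

Two points require work. The first is that sums of many wave vectors must be well separated, with an exponent that grows only slightly faster than the number of terms. We deduce this in Section \ref{sec:short} from a bound for near tangencies of plane curves. Its proof applies Guth's partitioning theorem \cite{Guth} in a space of jets, an idea we take from Ellenberg, Solymosi and Zahl \cite{ESZ} and Zahl \cite{Zahl1,Zahl2}. The second is that the waves with large denominator must not correlate with the weight. This is shown in Section \ref{sec:long}.

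\section{Statement of result}

We use coordinates $z=(x,y)\in\R^{n-1}\times\R_{>0}$ on $\HH$. Let $\Gamma$ be any lattice of isometries such that $\X$ is not compact, and let $\cV\subset\partial\HH$ be its set of cusp points. The cusps $\fa$ are the $\Gamma$-orbits in $\cV$. Fix a $\Gamma$-invariant family of disjoint open horoballs, one at each $v\in\cV$. Let $y_v(z)$ be the $y$-coordinate of $z$ after an isometry has moved the horoball at $v$ to $\{y>1\}$.

For a complex vector $c=(c_\fa)$, write $c_v=c_\fa$ when $v\in\fa$. The Eisenstein series is the meromorphic continuation of
\[
E(z,s;c)=\sum_{v\in\cV}c_v\,y_v(z)^s,\qquad \re s>2\rho .
\]
Its constant terms at the cusps form the vector $c\,y^s+\Phi(s)c\,y^{2\rho-s}$, where $\Phi$ is the scattering matrix. We put $\|c\|^2=\sum_\fa V_\fa|c_\fa|^2$, where $V_\fa$ is the volume of the cross-section $y=1$ of the cusp $\fa$. A subspace $\cW$ of vectors $c$ is called \emph{admissible} if for every $c\in\cW$ we have
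\begin{equation}\label{eq:H}
\Phi'(\rho+it)c=-2(\log t)\,\Phi(\rho+it)c+o(\log t),\qquad t\to+\infty .
\end{equation}
This condition is our only arithmetic input.

\begin{theorem}\label{thm:main}
Let $\cW$ be admissible, and let $\Omega\subset\HH$ be a closed Euclidean cube. Let $f$ be a real solution of $\nabla^2f+f=0$ on $\R^n$, and let $r,\eps_0>0$. There are $A,p>0$ with the following property. If $T$ is sufficiently large, $c\in\cW$, $\|c\|=1$, and $E_T=E(\cdot,\rho+iT;c)$ is real-valued, then
\begin{equation}\label{eq:main}
\Big\|\frac{E_T(z+yu/T)}{A\sqrt{\log T}}-f(u)\Big\|_{C^1(\{u\in\R^n:\ |u|\le r\})}<\eps_0
\end{equation}
for all $z=(x,y)$ in a subset of $\Omega$ of measure at least $p$.
\end{theorem}

\section{Notation and basic lemmas}

\subsection{Notation}
Put $L=\log T$. A quantity is \emph{negligible} if it is $O(T^{-N})$ for every $N$. Let $\Omega^+$ be the hyperbolic $1$-neighborhood of $\Omega$. Probabilities refer to a point $z$ chosen uniformly in $\Omega$, unless we say otherwise.

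Fix a point $o$ outside the horoballs. Viewing $\partial\HH$ from $o$, we identify it with $S^{n-1}$, which carries the uniform probability measure $\sigma$. Put
\[
N_v=y_v(o)^{-1}\ge1,\qquad \phi_v=\log y_v .
\]
Then $y_v(z)=\cP(z,v)/N_v$, where the Poisson kernel $\cP(z,\omega)$ is smooth and positive on $\HH\times\partial\HH$. The unit vector $\xi_\omega(z)=y\nabla\log\cP(z,\omega)$ is the direction from $z$ to $\omega$. The map $\omega\mapsto\xi_\omega(z)$ sends $\cP(z,\cdot)^{2\rho}\sigma$ to $\sigma$, and
\begin{equation}\label{eq:conf}
|\xi_\omega(z)-\xi_{\omega'}(z)|^2=\cP(z,\omega)\cP(z,\omega')\,|\omega-\omega'|^2 .
\end{equation}

Suppose that the horoball at $v$ is $\{y>1\}$. The horoball at $w\neq v$ is then a Euclidean ball of diameter $d_w\le1$, touching $\R^{n-1}$ at a point $a_w$. With $r_w^2=|x-a_w|^2+y^2$ we have
\begin{equation}\label{eq:coords}
y_w=\frac{d_wy}{r_w^2},\qquad \xi_w-\xi_v=-\frac{2y\,(x-a_w,y)}{r_w^2},\qquad |a_w-a_{w'}|^2\ge d_wd_{w'}\quad(w\ne w').
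\end{equation}
It follows that for all distinct $v,w\in\cV$ and all $z$,
\begin{equation}\label{eq:spacing}
|\xi_v(z)-\xi_w(z)|^2\ge4y_v(z)y_w(z).
\end{equation}
In particular the points with $N_v\le X$ are $X^{-1}$-separated, and there are $O(X^{2\rho})$ of them.

\subsection{Miscellaneous lemmas}

\begin{lemma}\label{lem:equi}
Let $0\le a<b$, and let $g$ be continuous on $S^{n-1}$. Uniformly for $z\in\Omega^+$ and $\|c\|=1$,
\[
\frac1L\sum_{T^a<N_v\le T^b}|c_v|^2y_v(z)^{2\rho}g(\xi_v(z))\longrightarrow\frac{b-a}{\vol\X}\int g\,d\sigma .
\]
\end{lemma}

\begin{proof}
Mixing of the geodesic flow implies that $X^{-2\rho}\sum_{v\in\fa,\,N_v\le X}\delta_v$ converges weakly to $V_\fa\sigma/(2\rho\vol\X)$ as $X\to\infty$; see \cite{EM,PP}. Apply partial summation with the test function $\cP(z,\omega)^{2\rho}g(\xi_\omega(z))$.
\end{proof}

We use non-stationary phase in the following form. Suppose that $w$ is supported in a set of diameter $O(\Delta)$, where $\Delta\le 1$, and that $\partial^\alpha w\ll_\alpha\Delta^{-|\alpha|}$. Suppose that on this set $\psi$ is real, $|\nabla\psi|\gg\lambda$, and $\partial^\alpha\psi\ll_\alpha\lambda\Delta^{1-|\alpha|}$ for $|\alpha|\ge2$. Repeated integration by parts gives
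\begin{equation}\label{eq:ibp}
\int w\,e^{iT\psi}\,dz\ll_N(T\lambda\Delta)^{-N}.
\end{equation}

\begin{lemma}\label{lem:orth}
Let $w$ be as above, supported in a fixed compact subset of $\HH$. Suppose that the functions $b_v$ satisfy $\partial^\alpha b_v\ll_\alpha1$ there. Fix $\eps>0$. For sums over points with $N_v\ll T^{1-\eps}\Delta$, we have, up to a negligible error,
\[
\int w\,\Big|\sum_vb_ve^{iT\phi_v}\Big|^2dz=\int w\sum_v|b_v|^2\,dz .
\]
\end{lemma}

\begin{proof}
The gradient of $\phi_v-\phi_{v'}$ has size $\asymp|v-v'|$, and its higher derivatives are $\ll|v-v'|$. Use \eqref{eq:spacing} and \eqref{eq:ibp}.
\end{proof}

\begin{lemma}\label{lem:hermite}
Let $Z$ be a standard real Gaussian variable. For each $k\ge1$ there is a real polynomial $p_k$ of degree $k$ such that $\E\,p_k(Z)^2=1$ and $\E\,(Z-\sqrt k)^2p_k(Z)^2\ll1$, with an absolute constant.
\end{lemma}

\begin{proof}
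Let $h_l$ be the orthonormal Hermite polynomials. Put $a=\sqrt k/2$ and $p=\sum_{l\le k}a^lh_l/\sqrt{l!}$, so that $\|p\|\ge1$. Let $D=d/dZ$, whose adjoint is $D^*=Z-D$. Since $Dh_l=\sqrt l\,h_{l-1}$, we have
\[
\|(D-a)p\|^2=a^{2k+2}/k!\le (k/4)(e/4)^k\ll1 .
\]
Since $[D,D^*]=1$, we also have $\|(D^*-a)p\|^2=\|(D-a)p\|^2+\|p\|^2$. Now $Z-\sqrt k=(D-a)+(D^*-a)$, so we may take $p_k=p/\|p\|$.
\end{proof}

\subsection{Scattering matrices}

\begin{lemma}\label{lem:examples}
With the natural choice of horoballs, the space of all vectors $c$ is admissible in cases {\rm(a)} and {\rm(b)}, and the space of constant vectors is admissible in case {\rm(c)}.
\end{lemma}

\begin{proof}
We use the bounds $\frac{\zeta'}{\zeta}(1+it)=o(\log t)$ and $\frac{L'}{L}(1+it,\chi)=o(\log t)$, where $\chi$ is a fixed ideal class character. They come from the Vinogradov--Korobov method; see \cite[Theorem 8.29]{IK} and \cite{Coleman}.

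In case (a), the point $v=(\gamma:\delta)\in\mathbb P^1(K)$ has height $y_v=\mathrm N(\mathfrak m)y/(|\gamma x+\delta|^2+|\gamma|^2y^2)$, where $\mathfrak m$ is the ideal generated by $\gamma$ and $\delta$. The vectors $c^\chi$ defined by $c^\chi_v=\chi(\mathfrak m)$ form a basis. By \cite{ES} or \cite[Chapter 8]{EGM},
\[
\Phi(s)c^\chi=\frac{\Lambda(s-1,\chi)}{\Lambda(s,\chi)}\,c^{\bar\chi},\qquad
\Lambda(s,\chi)=\Big(\frac{\sqrt{|d_K|}}{2\pi}\Big)^s\Gamma(s)L(s,\chi).
\]
By the functional equation, the logarithmic derivative of the scalar factor at $s=1+it$ is $-2\re\frac{\Lambda'}{\Lambda}(1+it,\chi)$. This is $-(2+o(1))\log t$ by Stirling's formula.

In case (b), $\Phi(s)=\zeta^*(2s-1)/\zeta^*(2s)$, where $\zeta^*$ is the completed zeta function. The same calculation applies.

In case (c), each primitive isotropic vector $v$ splits the lattice into a hyperbolic plane and a definite even unimodular lattice $\Lambda$ of rank $2\rho$. Write $q(\lambda)=|\lambda|^2/2$. The forward isotropic vectors not proportional to $v$ are $(\lambda,k,q(\lambda)/k)$, where $k\ge1$ divides $q(\lambda)$. For a primitive one, $a_w=\lambda/(\sqrt2k)$ and $d_w=1/k$. Over each $\Z_p$ the lattice $\Lambda$ is a sum of hyperbolic planes, so
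\[
\#\{\lambda\in\Lambda/k\Lambda:\ k\mid q(\lambda)\}=\frac1k\sum_{a\bmod k}\ \sum_{\lambda\in\Lambda/k\Lambda}e^{2\pi iaq(\lambda)/k}=k^{\rho-1}\sum_{a\bmod k}\gcd(a,k)^\rho .
\]
We sum this against $k^{-s}$, remove the imprimitive vectors, and integrate over $x$. At every cusp, the result is that $\Phi(s)$ multiplies constant vectors by
\[
(2\pi)^\rho\,\frac{\Gamma(s-\rho)}{\Gamma(s)}\cdot\frac{\zeta(s-2\rho+1)\,\zeta(s-\rho)}{\zeta(s)\,\zeta(s-\rho+1)} .
\]
At $s=\rho+it$, each zeta function in the numerator has logarithmic derivative $-(1+o(1))\log t$, by the functional equation. The other factors contribute $o(\log t)$.
\end{proof}

\section{Initial developments}\label{sec:initial}

From now on $E_T$ is as in Theorem \ref{thm:main}. Put
\[
\beta=\frac1{150n},\qquad \Delta=T^{-\beta}.
\]
Let $0<\eta\le\beta/4$ be a constant depending only on $n$, to be chosen in Section \ref{sec:short}. Fix a small $\eps>0$. Choose a smooth function $0\le\theta\le1$ that is supported in $[-1+\eps,-\eps]$ and equals $1$ on $[-1+2\eps,-2\eps]$. The sums of \emph{short} and of \emph{long} waves are
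\[
S=\sum_{N_v\le T^\eta}c_vy_v^{\rho+iT},\qquad R=\sum_{N_v>T^\eta}c_v\,\theta(\phi_v/L)\,y_v^{\rho+iT}.
\]

\begin{proposition}\label{prop:approx}
If $T$ is large in terms of $\eps$, then, with constants independent of $\eps$,
\[
\int_{\Omega^+}\big(|E_T|^2+|R|^2\big)\,dz\ll L,\qquad \int_{\Omega^+}|E_T-2\re(S+R)|^2\,dz\ll\eps L .
\]
\end{proposition}

\begin{proof}
We recall some standard facts \cite{EGM,Iwaniec,Muller}. The matrix $\Phi(s)$ is unitary for $\re s=\rho$. In $\re s\ge\rho$ it has finitely many poles, which are simple and lie in $(\rho,2\rho]$, and away from them it is bounded in vertical strips. Let $E_T^Y$ denote $E_T$ with its constant terms removed above a fixed height $Y>1$. We take $Y$ so large that $E_T^Y=E_T$ on $\Omega^+$. The Maass--Selberg relation and \eqref{eq:H} give
\begin{equation}\label{eq:MS}
\int_\X|E_T^Y|^2=2\log Y-\langle\Phi'(\rho+iT)c,\Phi(\rho+iT)c\rangle+O(1/T)=(2+o(1))L .
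\end{equation}
Since $E_T$ is real, $\Phi(\rho+iT)c=\bar c$.

Consider the incomplete Eisenstein series $M=\sum_{v\in\cV}c_v\theta(\phi_v/L)y_v^{\rho+iT}$. By \eqref{eq:spacing}, it vanishes above height $T$ in every cusp. Write $\widehat\theta(\tau)=\int\theta(u)e^{-iu\tau}du$. Mellin inversion and a shift of contour show that its vector of constant terms is
\[
M_0(y)=c\,y^{\rho+iT}\theta\Big(\frac{\log y}L\Big)+\frac{y^{\rho-iT}}{2\pi}\int_\R L\widehat\theta(L\tau)\,\Phi(\rho+iT+i\tau)c\;y^{-i\tau}\,d\tau ,
\]
apart from residues that are negligible for $T^{-1}\le y\le T$. Integrating \eqref{eq:H}, we get
\[
\Phi(\rho+iT+i\tau)c=e^{-2iL\tau}\bar c+o(1)
\]
when $L\tau$ is bounded. The main term here contributes $\bar c\,y^{\rho-iT}\theta(-2-L^{-1}\log y)$ to $M_0$, which vanishes for $y\ge T^{-1}$. By Plancherel's theorem, unitarity and dominated convergence,
\begin{equation}\label{eq:M0}
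\int_{1/T}^T\Big\|M_0(y)-c\,y^{\rho+iT}\theta\Big(\frac{\log y}L\Big)\Big\|^2\frac{dy}{y^n}=o(L).
\end{equation}

Unfolding $M$, and discarding the integrals that contain $y^{\pm2iT}$, we obtain
\[
\int_\X E_T\overline M=L\int\theta+o(L),\qquad \int_\X|M|^2=L\int\theta^2+o(L),\qquad \int_\X M^2=o(L).
\]
Replacing $E_T$ by $E_T^Y$ in the first formula subtracts the pairing of the two constant terms over $Y<y<T$. This is $o(L)$ by \eqref{eq:M0} and Cauchy--Schwarz. Together with \eqref{eq:MS}, we find
\[
\int_\X|E_T^Y-2\re M|^2=2L\int_{-1}^0(1-\theta)^2+o(L)\ll\eps L .
\]
On $\Omega^+$, the difference $M-S-R$ involves only points with $N_v\ll T^{2\eps}$. Lemma \ref{lem:orth}, at unit scale, shows that its mean square is $\ll\eps L$. The same lemma gives the bound for $R$.
\end{proof}

\section{Polynomial partitioning approach to the short waves}\label{sec:short}

\subsection{Statement of result}
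Let $j_0$ be a large integer depending only on $n$, and fix $J>j_0$. In this section and the next, implied constants may depend on $J$. The \emph{levels} are the indices $j\in\{0,j_0,j_0+1,\dots,J\}$. We set
\begin{equation}\label{eq:levels}
\eta_0=\eta,\quad k_0=1,\qquad\qquad \eta_j=2^{-j},\quad k_j=\Big\lceil\frac{2^j}{(j\log j)^2}\Big\rceil\quad(j\ge j_0).
\end{equation}
We assume that $2^{-j_0}<\eta$, and that $k_{j+1}\ge\frac32k_j$ for $j\ge j_0$. Let $\eta_j'$ be the value of $\eta_i$ at the level $i$ that follows $j$, and put $\eta_J'=0$. Let $\cV_j$ consist of the points with $T^{\eta_j'}<N_v\le T^{\eta_j}$, with the lower bound omitted when $j=J$.

For a fixed smooth function $g:S^{n-1}\to\C$, define a random variable of level $j$ by
\[
Z_j[g]=\frac{2}{\sqrt L}\re\sum_{v\in\cV_j}c_v\,y_v(z)^{\rho+iT}g(\xi_v(z)).
\]
By Lemma \ref{lem:orth}, it is bounded in $L^2$. In the \emph{Gaussian model}, these variables are replaced by centered jointly Gaussian ones. They are independent for different levels, and
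\begin{equation}\label{eq:cov}
\E_\infty\, Z_j[g]Z_j[g']=\sigma_j^2\re\int g\,\overline{g'}\,d\sigma,\qquad \sigma_j^2=\frac{2(\eta_j-\eta_j')}{\vol\X}.
\end{equation}
Here $\E_\infty$ denotes expectation in the model. A fixed real polynomial $Q$ in finitely many of the $Z_j[g]$ is \emph{allowed} if its degree in the variables of level $j$ is at most $2k_j$, for every $j$.

For an integer vector $\m=(m_v)$, put $\psi_\m=\sum m_v\phi_v$. Let $\cN_j$ be the set of $\m$ that are supported on $\bigcup_{i\le j}\cV_i$ and satisfy $\sum_{v\in\cV_i}|m_v|\le2k_i$ for each $i\le j$.

Divide $\Omega$ into equal cubes $B$ of side $\asymp\Delta$, with centers $z_B$. We call a set of vectors $\m$ \emph{spaced on $B$} if $|\nabla\psi_\m-\nabla\psi_{\m'}|\ge\Delta^{1/2}$ throughout $2B$ for any two distinct members. For coefficients supported on such a subset of $\cN_J$, we have
\begin{equation}\label{eq:bessel}
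\frac1{|B|}\int_B\Big|\sum_\m q_\m e^{iT\psi_\m}\Big|^2dz\le(1+o(1))\sum_\m|q_\m|^2 .
\end{equation}
This follows from \eqref{eq:ibp}, applied to a smooth majorant of $1_B$ whose integral is arbitrarily close to $|B|$.

On each cube we \emph{freeze} the amplitudes $y_v^\rho g(\xi_v)$ at their values at $z_B$. An allowed polynomial $Q$ then becomes a Laurent polynomial in the variables $e^{iT\phi_v}$, which we write as $\sum_{\m\in\cN_J}q_\m(B)e^{iT\psi_\m}$.

\begin{proposition}\label{prop:short}
The constants $\eta$ and $j_0$ can be chosen so that
\begin{equation}\label{eq:length}
n\sum_{j\ge j_0}k_j\eta_j\le\eta/10
\end{equation}
and so that the following holds for every $J$. There are sets $\cN_J(B)\subset\cN_J$, spaced on $B$, such that for each allowed polynomial $Q$:
\begin{enumerate}
\item[(i)] $\sum_\m|q_\m(B)|^2\to\E_\infty Q^2$, uniformly in $B$;
\item[(ii)] $Q-Q^\flat\to0$ in probability, where $Q^\flat=\sum_{\m\in\cN_J(B)}q_\m(B)e^{iT\psi_\m}$ on $B$.
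\end{enumerate}
\end{proposition}

\subsection{Near tangencies of rational functions}
Zeros are counted with multiplicity.

\begin{lemma}\label{lem:cuts}
For $d,m\ge1$ there is a constant $C=C(d,m)$ with the following property. Given a set of $N$ real rational functions of degree at most $d$, one can attach to each member $f$ a set $\mathcal Z_f\subset\C$ of at most $CN^{2/m}$ points, as follows. Whenever $f\ne g$ and $f-g$ has at least $m$ zeros in a disc $|t-t_0|\le r$ with $t_0\in\R$ and $r>0$, the disc $|t-t_0|\le Cr$ meets $\mathcal Z_f\cup\mathcal Z_g$.
\end{lemma}

\begin{proof}
Write $\mathsf Jf=(f,f',\dots,f^{(m-1)})$. The graph of $\mathsf Jf$ is an algebraic curve in $\R^{1+m}$, defined by $m$ equations of bounded degree. By Guth's theorem \cite{Guth}, for each $D$ there is a nonzero polynomial $P(t,Y)$ of degree at most $D$ such that every component of $\{P\neq0\}$ meets at most $C_1D^{-m}N$ of these curves. We call the components cells. Each curve meets at most $C_1D$ cells, since $P(t,\mathsf Jf(t))$ has degree $O(D)$. Here $C_1$ depends only on $d$ and $m$. Fix $D$ so that $C_1D^{-m}<1$ and $C_1^{1+2/m}\le D/2$.

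We argue by induction on $N$. Let $\mathcal Z_f^0$ consist of the poles of $f$, together with the zeros of all those functions $(\partial_Y^\alpha P)(t,\mathsf Jf(t))$ that do not vanish identically. It has $O(1)$ elements. Apply the inductive hypothesis to the curves meeting each cell, and let $\mathcal Z_f$ be the union of $\mathcal Z_f^0$ and the resulting sets. Then
\[
|\mathcal Z_f|\le O(1)+C_1D\cdot C(C_1D^{-m}N)^{2/m}\le CN^{2/m},
\]
provided that $C$ is large. It now suffices to prove the following claim for large $C$. If $f,g,t_0,r$ are as in the statement and the disc $|t-t_0|\le Cr$ misses $\mathcal Z^0_f\cup\mathcal Z_g^0$, then $P(t_0,\cdot)$ has no zero on the segment from $\mathsf Jf(t_0)$ to $\mathsf Jg(t_0)$. Indeed, the two curves then meet a common cell.

Suppose that the claim fails for a sequence of data with $C\to\infty$ and with $d,m,D$ fixed. We pass to subsequences freely. Put $t=t_0+ru$, and write $(g-f)(t)=a\,h(u)$ with $a>0$ and $\sup_{|u|\le1}|h|=1$. The rational function $h$ has bounded degree and no poles in $|u|\le C$. It therefore converges locally uniformly to a nonzero real polynomial $p$. By Hurwitz's theorem, $\deg p\ge m$.

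Let $\mathsf D=\mathrm{diag}(a,ar^{-1},\dots,ar^{1-m})$ and
\[
P_u(Y)=P(t,\mathsf Jf(t)+\mathsf DY).
\]
Note that $\mathsf Jg(t)=\mathsf Jf(t)+\mathsf D\,\mathsf Jh(u)$. Hence $(\partial^\alpha P_u)(0)$ and $(\partial^\alpha P_u)(\mathsf Jh(u))$ are rational functions of $u$, of bounded degree, and each either vanishes identically or has no zeros and no poles in $|u|\le C$. For fixed $u$, each of them is thus $1+o(1)$ times its value at $u=0$.

In particular $P_0\ne0$, because $P\neq0$. After rescaling $P$, we may assume that $P_0$ converges to a nonzero polynomial $P_*$. Then $P_u\to P_*$ for every $u$, and
\[
(\partial^\alpha P_*)(\mathsf Jp(u))=(\partial^\alpha P_*)(\mathsf Jp(0))\qquad\text{for all $\alpha$ and all real $u$}.
\]
By Taylor's formula, $P_*$ is invariant under translation by $\mathsf Jp(u)-\mathsf Jp(0)$. Being a polynomial, it is invariant under all real multiples of this vector. These vectors span $\R^m$, since $p,p',\dots,p^{(m-1)}$ have distinct positive degrees. So $P_*$ is a nonzero constant. Far along the sequence, $P_0$ therefore has no zero on the bounded segment from $0$ to $\mathsf Jh(0)$. This is a contradiction.
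\end{proof}

Let $I_0=[-1/4,1/4]$. Let $\mathcal R_d$ be the set of real rational functions of degree at most $d$ that have no poles in $|t|<1$ and are bounded by $d$ on $I_0$. A finite family $\mathcal F$ of functions is \emph{$(\delta,\tau)$-separated} if there are sets $\mathcal B_f\subset I_0$, each of measure at most $\tau$, such that
\[
|f(t)-\tilde f(t)|\ge\delta\qquad\text{for distinct $f,\tilde f\in\mathcal F$ and all $t\in I_0\setminus(\mathcal B_f\cup\mathcal B_{\tilde f})$}.
\]
It is important that the loss in the next lemma does not depend on the size of $\mathcal F$.

\begin{lemma}\label{lem:sep}
Let $\mathcal F$ be $(\delta,\tau)$-separated, where $\delta,\tau\le1/2$, and let $\mathcal G$ have at most $\mu$ members. Suppose that all sums $f+g$ with $(f,g)\in\mathcal F\times\mathcal G$ lie in $\mathcal R_d$. Suppose also that the sums given by two distinct pairs always differ by at least $\delta$ somewhere on $I_0$. Then $\mathcal F+\mathcal G$ is $(\delta',\tau')$-separated, where
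\[
\delta'\gg_d\delta\,\tau^{2d}\mu^{-2(1+\log2d)},\qquad \tau'\ll_d\tau\log(1/\delta).
\]
\end{lemma}

\begin{proof}
A difference $h$ of two sums is a polynomial of degree at most $2d$, divided by a polynomial of size $\asymp1$ on $|t|\le1/2$. So $h'\ll1$ on $I_0$. Moreover, for a dyadic subinterval $I$ of $I_0$, the supremum of $|h|$ on $I$ is comparable to its maximum over $2d+1$ equally spaced points of $I$, and to its supremum on the parent of $I$. Let $c_1<1$ be small in terms of $d$. We consider the dyadic intervals down to a length $\asymp\delta$ on which every such $h$ oscillates by at most $c_1\delta/2$.

Call $F=f+g$ \emph{active} on $I$ if $|I\cap\mathcal B_f|\le|I|/2$. The intervals on which $F$ is not active cover a set of measure at most $2\tau$. Map the functions active on $I$ to $\R^{2d+1}$ by their values at the equally spaced points. Cover this space by cubes of side $2c_1\delta$, with bounded overlap, so that any two points at distance at most $c_1\delta$ in the maximum norm share a cube. The functions mapped into one cube form a \emph{cluster}.

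Since $c_1$ is small, two members of a cluster differ by less than $\delta$ throughout $I$. Given $t\in I$ and $g\in\mathcal G$, a cluster therefore has at most one member $f+g$ with $t\notin\mathcal B_f$. Integrating over $t$, we see that a cluster has at most $2\mu$ members.

Apply Lemma \ref{lem:cuts} to every cluster, for each $m\le2d$, and put $r_m=\tau\mu^{-2/m}|I|$. The points of $I$ within distance $Cr_m$ of $\mathcal Z_F$ form a set of measure $\ll\tau|I|$. Let $\mathcal B_F$ be the union of these sets, over all $m$, $I$ and clusters containing $F$, together with the intervals on which $F$ is not active. Then $|\mathcal B_F|\ll\tau\log(1/\delta)$.

Now let $F\ne\tilde F$, $h=F-\tilde F$, and $t\notin\mathcal B_F\cup\mathcal B_{\tilde F}$. Choose the largest of our intervals $I\ni t$ with $\sup_I|h|\le c_1\delta$. If there is none, then $|h(t)|\ge c_1\delta/2$ and we are done. Otherwise $I\neq I_0$, and comparison with the parent gives $\sup_I|h|\gg\delta$. The functions $F$ and $\tilde F$ share a cluster on $I$. Hence the $m$-th nearest zero of $h$, if it exists, is at distance more than $r_m$ from $t$. Factoring the numerator of $h$, we conclude that
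\[
|h(t)|\gg\sup_I|h|\prod_{m\le2d}\frac{r_m}{|I|}\gg\delta\,\tau^{2d}\mu^{-2(1+\log2d)}.\qedhere
\]
\end{proof}

\subsection{Separation of frequencies}
Put $a_\m=\prod_vN_v^{-\rho|m_v|}$. Since $\sum_{N_v\le T}N_v^{-2\rho}\ll L$, we have $\sum_{\m\in\cN_J}a_\m^2\ll L^{O(1)}$.

\begin{lemma}\label{lem:good}
One can choose $\eta$ and $j_0$, satisfying \eqref{eq:length}, so that the following holds for every $J$. For all but a proportion $o(1)$ of the cubes $B$, there is for each level $j$ a set $\cN_j(B)\subset\cN_j$, spaced on $B$, with
\begin{equation}\label{eq:pruned}
\sum_{\m\in\cN_j\setminus\cN_j(B)}a_\m^2\le T^{-2n\eta_j}.
\end{equation}
\end{lemma}

\begin{proof}
Choose a unit tangent vector $(z_0,e)$ over $\Omega^+$ at random, according to Liouville measure. Let $z(t)$ be the point at signed distance $\operatorname{artanh}t$ along its geodesic, and put $\alpha_v=\xi_v(z_0)\cdot e$. At distance $s$ along the geodesic, $y_v=y_v(z_0)/(\cosh s-\alpha_v\sinh s)$. So the derivative of $\phi_v$ along the geodesic at $z(t)$ is
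\[
b_v(t)=\frac{\alpha_v-t}{1-\alpha_vt}=\alpha_v-(1-\alpha_v^2)\sum_{l\ge1}\alpha_v^{l-1}t^l .
\]
For $\m\in\cN_j$, the function $b_\m=\sum m_vb_v$ lies in $\mathcal R_{d_j}$, where $d_j=2\sum_{i\le j}k_i\le8k_j$.

The probability that $|\alpha_v-\alpha_w|<\lambda|v-w|$ is $O(\lambda)$, and the probability that $1-\alpha_v^2<\lambda$ is $O(\lambda^{1/2})$. By \eqref{eq:spacing} and a union bound, with probability $1-o(1)$ we have
\[
1-\alpha_v^2\ge L^{-1}N_v^{-2n},\qquad|\alpha_v-\alpha_w|\ge L^{-1}N_w^{-2n}\qquad(v\ne w,\ N_v\le N_w)
\]
for all $v,w\in\cV$. Fix such a tangent vector.

Let $\m\ne0$ be a difference of two elements of $\cN_J$, and let $v$ be a point of its support with least $N_v$. Put $q(\alpha)=\prod_w(\alpha-\alpha_w)$, the product being over the other points of the support. Then
\[
m_v(1-\alpha_v^2)q(\alpha_v)=\sum_wm_w(1-\alpha_w^2)q(\alpha_w),
\]
and the right side is a bounded linear combination of boundedly many Taylor coefficients of $b_\m$. Thus for large $T$,
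\[
\sup_{I_0}|b_\m|\ge\delta_*:=T^{-9n\sum_jk_j\eta_j}.
\]

Starting from the family $\{0\}$ and $\delta=\delta_*$, we add the levels in the order $0,j_0,\dots,J$ by Lemma \ref{lem:sep}. At level $j$ we take
\[
d=d_j,\qquad\mu=T^{2nk_j\eta_j},\qquad\tau=T^{-3n\eta_j}.
\]
This value of $\tau$ is permitted because the $\eta_j$ strictly decrease. It follows that $\{b_\m:\m\in\cN_j\}$ is $(T^{-\gamma},O(LT^{-3n\eta_j}))$-separated for every $j$ and all large $T$, where
\begin{equation}\label{eq:cost}
\gamma\le C_n\sum_jk_j\eta_j\log(2k_j)\le C_n'\Big(\eta+\sum_{j\ge j_0}\frac1{j(\log j)^2}\Big).
\end{equation}
The constants $C_n,C_n'$ depend only on $n$. We choose $\eta$ small, and then $j_0$ large, so that $\gamma\le\beta/3$ and \eqref{eq:length} holds.

Take $t\in I_0$ at random, and delete from each $\cN_j$ the vectors whose exceptional set contains $t$. By Markov's inequality, \eqref{eq:pruned} holds for all $j$ with probability $1-o(1)$. The remaining phases have gradients that are $\gg T^{-\beta/3}$ apart at $z(t)$. Their second derivatives are bounded, so they are spaced on any cube containing $z(t)$. Finally, the geodesic flow preserves Liouville measure. Hence the random point $z(t)$ has density $\gg1$ on $\Omega$, and the lemma follows.
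\end{proof}

\subsection{Proof of Proposition \ref{prop:short}}
The sum in (i) is the mean square of the frozen polynomial when the $e^{iT\phi_v}$ are replaced by independent variables, uniform on the unit circle. Each $Z_j[g]$ then becomes a sum of independent centered terms of size $O(L^{-1/2})$. The covariances tend to \eqref{eq:cov}, by Lemma \ref{lem:equi}. Lindeberg's theorem gives convergence in law, and Hoeffding's inequality gives convergence of moments. This proves (i).

For (ii), we use the sets of Lemma \ref{lem:good}, and put $\cN_J(B)=\emptyset$ on the exceptional cubes. Freezing changes each $Z_j[g]$ by $O(\Delta T^{\rho\eta})=o(1)$, and these variables are bounded in probability. By linearity it suffices to treat a frozen monomial $Y_1\cdots Y_l$. We order its factors so that their levels satisfy $j(1)\le\dots\le j(l)$. We also append a factor $Y_{l+1}=1$, and give it the level $J$.

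Put $Q_i=Y_1\cdots Y_i$. Let $Q_i^\flat$ be the part of this Laurent polynomial supported on $\cN_{j(i)}(B)$, and put $Q_0=Q_0^\flat=1$. The coefficients of $Q_i$ are $\ll L^{O(1)}a_\m$. With $j=j(i)$, consider
\[
D_i=Q_{i-1}^\flat Y_i-Q_i^\flat=(Q_{i-1}^\flat-Q_{i-1})Y_i+(Q_i-Q_i^\flat).
\]
The coefficients of $Y_i$ have $\ell^1$-norm $\ll T^{\rho\eta_j}$. By \eqref{eq:pruned} and the ordering of the factors, the second expression shows that the coefficients of $D_i$ have squared $\ell^2$-norm $\ll L^{O(1)}T^{(2\rho-2n)\eta_j}$. The first expression shows that they are supported on $O(T^{2\rho\eta_j})$ translates of spaced sets. By \eqref{eq:bessel} and Cauchy--Schwarz,
\[
\frac1{|B|}\int_B|D_i|^2\,dz\ll L^{O(1)}T^{(4\rho-2n)\eta_j}=L^{O(1)}T^{-2\eta_j}=o(1).
\]
Since $Q_i-Q_i^\flat=(Q_{i-1}-Q_{i-1}^\flat)Y_i+D_i$, induction shows that $Q_i-Q_i^\flat\to0$ in probability. The case $i=l+1$ is (ii). \qed

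\section{Analysis of the long waves}\label{sec:long}

\subsection{Statement of result}
For each cube let $w_B\ge0$ be supported in $2B$, with $\partial^\alpha w_B\ll_\alpha\Delta^{-|\alpha|}$. Implied constants in this section may depend on $\eps$.

\begin{proposition}\label{prop:long}
Let $\psi$ be a real function on $\Omega^+$ with $\partial^\alpha\psi\ll_\alpha1$ for $|\alpha|\ge1$. Then
\[
\sum_{B:\ |\nabla\psi(z_B)|\ge\Delta^{1/2}/2}\Big|\int w_B\,|R|^2e^{iT\psi}\,dz\Big|\ll T^{-\eta/3}.
\]
\end{proposition}

By a smooth partition of unity in the heights, we write $R=\sum_XR_X$ on $\Omega^+$, where
\[
R_X=\sum_{N_v>T^\eta}c_vW_X(Xy_v)\,y_v^{\rho+iT}.
\]
Here $X$ runs over powers of $2$ with $T^\eta\ll X\le T$. The functions $W_X$ are supported in $[1/2,2]$, and their derivatives are bounded uniformly. Waves with $X>T^{1-2\beta}$ are too crowded for Lemma \ref{lem:orth} to apply on a cube. We treat them first.

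\subsection{A fourth moment in thin cones}
Put $\delta=T^{-1+2\beta}$. Fix a smooth function $\varkappa\ge0$ supported in $[-1,1]$, with $\varkappa(0)=1$. For $\xi\in S^{n-1}$, define
\[
H(z,\xi)=\sum_{v\in\cV}\varkappa\big(|\xi_v(z)-\xi|^2/\delta^2\big)\,c_vW_X(Xy_v(z))\,y_v(z)^{\rho+iT}.
\]
This is a function on the unit tangent bundle $S\X$.

\begin{lemma}\label{lem:fourth}
If $T^{1-2\beta}<X\le T$, then $\int_{S\X}|H|^4\ll\delta^{4\rho}$.
\end{lemma}

\begin{proof}
Put $q=X\delta$, so that $1\le q\le T^{2\beta}$. Expand $H^2\overline H{}^2$ as a sum over $v_1,\dots,v_4$. By \eqref{eq:spacing}, the sum $H$ has $O(q^{2\rho})$ nonzero terms at any point. So the terms with $\{v_1,v_2\}=\{v_3,v_4\}$ contribute $\ll q^{4\rho}X^{-4\rho}=\delta^{4\rho}$.

In the other terms we integrate over $\xi$ and unfold the sum over $v_1$. We may then assume that the horoball at $v_1$ is $\{y>1\}$ and that $y\asymp X^{-1}$. A smooth partition of unity for the stabilizer of $v_1$ restricts $x$ to a fixed ball.

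Let $w\ne v_1$ be one of the other points. Where the integrand is nonzero, $y_w\asymp y$ and $|\xi_w-\xi_{v_1}|\le2\delta$. By \eqref{eq:coords}, this gives
\[
q^{-2}\ll r_w^2\asymp d_w\le1 .
\]
The possible points $a_w$ are therefore bounded and $\gg q^{-2}$ apart. So there are $O(q^{12\rho})$ triples $(v_2,v_3,v_4)$. We also have $\nabla_x\xi_w\ll y/r_w^2\ll q\delta$ and $\nabla_x\phi_w\ll q$. Each triple thus contributes
\begin{equation}\label{eq:triple}
\ll\delta^{2\rho}X^{-2\rho}\sup_{y\asymp1/X}\Big|\int b(x)e^{iT\varphi(x)}\,dx\Big|,\qquad \varphi=\sum_wn_w\log r_w^2,
\end{equation}
where $b$ has bounded support, $b\ll1$ and $\nabla b\ll q$. The sum defining $\varphi$ runs over at most three distinct points, with bounded nonzero integers $n_w$. It is not empty, because the quadruple is not diagonal.

We have $\partial_{x_1}\varphi=2p/\prod_wr_w^2$, where
\[
p(x)=\sum_wn_w(x-a_w)_1\prod_{w'\ne w}r_{w'}^2
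\]
has degree at most $5$ and bounded coefficients. For any $w$ in the sum,
\[
|\partial_{x_1}p(a_w)|=|n_w|\prod_{w'\ne w}|a_w-a_{w'}|^2+O(y^2)\gg q^{-8}.
\]
So some coefficient of $p$ is $\gg q^{-8}$. By Remez's inequality, the part of our ball where $|p|\le2T^{-1/3}$ has measure $\ll(q^8T^{-1/3})^{1/5}$. Remove it with a smooth function of $T^{1/3}p$. On what remains, $|\partial_{x_1}\varphi|\gg T^{-1/3}$ and $\partial_{x_1}^2\varphi\ll q^2$, so one integration by parts gives $O(q^2T^{-1/3})$.

The integral in \eqref{eq:triple} is therefore $\ll q^2T^{-1/15}$. Altogether the off-diagonal terms contribute $\ll\delta^{4\rho}q^{10\rho+2}T^{-1/15}$. This suffices, since $q^{10\rho+2}\le T^{10n\beta}=T^{1/15}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:long}}
For a cube in the sum, let $\upsilon$ be the value of $y\nabla\psi$ at $z_B$. With a large constant $C$, put
\[
\Theta_B=\big\{\omega\in\partial\HH:\ \big|\,|\xi_\omega(z_B)\pm\upsilon|-1\big|\le C\Delta\ \text{ for some choice of sign}\big\}.
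\]
Since $|\upsilon|\gg\Delta^{1/2}$, this confines $\xi_\omega(z_B)\cdot\upsilon/|\upsilon|$ to two intervals of length $O(\Delta^{1/2})$. So $\sigma(\Theta_B)\ll\Delta^{1/4}$, and the $X^{-1}$-neighborhood of $\Theta_B$ has measure $\ll\Delta^{1/4}+X^{-1/2}$.

If $X\le T^{1-2\beta}$, let $R_{X,B}$ be the part of $R_X$ with $v\in\Theta_B$. If $X>T^{1-2\beta}$, the condition $N_v>T^\eta$ is automatic on $\Omega^+$. In that case
\[
R_X(z)=\kappa^{-1}\int_{\partial\HH}H(z,\xi_\omega(z))\,\cP(z,\omega)^{2\rho}\,d\sigma(\omega),
\]
where $\kappa\asymp\delta^{2\rho}$ does not depend on $z$. We then let $R_{X,B}$ be the part of this integral over $\Theta_B$. By \eqref{eq:conf}, the cutoffs $\varkappa(|\xi_v(z)-\xi_\omega(z)|^2/\delta^2)$ have bounded derivatives in $z$.

Suppose that one of $v,v'$ occurs in a remainder $R_X-R_{X,B}$. As $\xi_v$ and $\xi_{v'}$ are unit vectors, the phase $\phi_v-\phi_{v'}+\psi$ then has gradient $\gg\Delta$ on $2B$. Its contribution is negligible by \eqref{eq:ibp}. Up to a negligible error, the sum to be estimated is therefore
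\begin{equation}\label{eq:bands}
\ll L\sum_X\sum_B\int w_B|R_{X,B}|^2\,dz .
\end{equation}

For $X\le T^{1-2\beta}$, Lemma \ref{lem:orth} and \eqref{eq:spacing} show that the sum over $B$ is $\ll\Delta^{1/4}+X^{-1/2}$. For larger $X$, we expand the square as an integral over $\omega$ and $\omega'$. Since $T\delta\Delta=T^\beta$, the pairs with $|\omega-\omega'|$ exceeding a large multiple of $\delta$ are negligible by \eqref{eq:ibp}. Thus, up to a negligible error,
\[
\sum_B\int w_B|R_{X,B}|^2\,dz\ll\delta^{-2\rho}\sum_B\int_{2B}\int_{\Theta_B}|H(z,\xi_\omega(z))|^2\,d\sigma(\omega)\,dz\ll\Delta^{1/8}.
\]
The last step uses Cauchy--Schwarz and Lemma \ref{lem:fourth}: the sets $2B\times\Theta_B$ have total measure $O(\Delta^{1/4})$, and they map to $S\X$ with bounded multiplicity. So \eqref{eq:bands} is $\ll L^2(\Delta^{1/8}+T^{-\eta/2})\ll T^{-\eta/3}$, because $\eta\le\beta/4$. \qed

\section{Completion of the proof, and choice of parameters}

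In this section, the constants denoted by $C$ do not depend on $J$ or $\eps$.

By truncating the expansion of $f$ in spherical harmonics and rescaling, we reduce Theorem \ref{thm:main} to the case
\[
f(u)=\int g(\xi)e^{i\xi\cdot u}\,d\sigma(\xi),\qquad g\text{ smooth},\quad g(-\xi)=\overline{g(\xi)},\quad\int|g|^2d\sigma=1 .
\]
In particular $|f|\le1$. Define random functions of $u\in\R^n$, and random variables, by
\[
F(u)=L^{-1/2}E_T(z+yu/T),\qquad G_j(u)=Z_j[e^{i\xi\cdot u}],\qquad X_j=Z_j[\,\overline g\,].
\]
With the polynomials of Lemma \ref{lem:hermite}, put
\[
\Pi=\prod_{j=j_0}^Jp_{k_j}(X_j/\sigma_j),\qquad A=\sum_{j=j_0}^J\sigma_j\sqrt{k_j}.
\]

Take any sequence of pairs $(T,c)$ as in the theorem, with $T\to\infty$. Proposition \ref{prop:approx}, Lemma \ref{lem:orth} and interior elliptic estimates show that the laws of $(F,(G_j),(X_j))$ are tight for local $C^\infty$ convergence. Pass to a subsequence along which they converge, and write $\E_*$ for expectation in the limit. The limit of $F$ solves the Helmholtz equation.

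By Proposition \ref{prop:short}, \eqref{eq:bessel} and Fatou's lemma, every allowed polynomial satisfies
\begin{equation}\label{eq:fatou}
\E_*Q^2\le\E_\infty Q^2 .
\end{equation}
Apply this to $Q=\Pi^2-\lambda$, cancel $\lambda^2$, and let $\lambda\to\pm\infty$. We obtain the exact value
\begin{equation}\label{eq:mass}
\E_*\Pi^2=\E_\infty\Pi^2=1 .
\end{equation}

In the Gaussian model, $G_j(u)$ is the sum of $f(u)X_j$ and a centered variable that is independent of all the $X_i$ and has variance at most $\sigma_j^2$. So \eqref{eq:fatou} and Lemma \ref{lem:hermite} give
\begin{equation}\label{eq:shift}
\E_*\Pi^2G_0(u)^2\le\sigma_0^2,\qquad\E_*\Pi^2\big(G_j(u)-\sigma_j\sqrt{k_j}\,f(u)\big)^2\le C\sigma_j^2\quad(j\ge j_0).
\end{equation}

Next we bound $V=F-\sum_jG_j$. Fix $u$, and write $z_u=z+yu/T$. Linearizing the short waves gives $2L^{-1/2}\re S(z_u)=\sum_jG_j(u)+o(1)$. By Proposition \ref{prop:approx}, for large $T$,
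\begin{equation}\label{eq:V}
\E\,\big|V(u)-2L^{-1/2}\re R(z_u)\big|^2\le C\eps .
\end{equation}
We claim that, for large $T$,
\begin{equation}\label{eq:twisted}
\E\,|\Pi^\flat(z)R(z_u)|^2\le CL .
\end{equation}
To see this, majorize each $1_B$ by a smooth function supported in $\frac32B$, and expand $|\Pi^\flat|^2$. The diagonal contributes at most $CL$, by Proposition \ref{prop:short}(i) and Proposition \ref{prop:approx}. The polynomial $\Pi$ has no variable of level $0$. So by \eqref{eq:length} it involves at most $T^{\eta/10}$ vectors $\m$, and its coefficients are bounded. For each pair $\m\neq\m'$ we make the linear change of variable $z\mapsto z_u$ and apply Proposition \ref{prop:long}. This is permitted because the sets $\cN_J(B)$ are spaced. The off-diagonal terms contribute $\ll_{J,\eps,u}T^{\eta/5-\eta/3}=o(1)$, which proves \eqref{eq:twisted}.

For any $N>0$, the bounds \eqref{eq:V} and \eqref{eq:twisted}, Proposition \ref{prop:short}(ii) and Fatou's lemma give
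\[
\E_*\min(N,\Pi^2)\,V(u)^2\le C+CN\eps .
\]
The limiting law does not depend on $\eps$. We let $\eps\to0$ and then $N\to\infty$, and get $\E_*\Pi^2V(u)^2\le C$. Since $\sum_j\sigma_j\le C$, this bound and \eqref{eq:shift} combine, by Minkowski's inequality, to give
\[
\E_*\Pi^2\big(F(u)-Af(u)\big)^2\le C .
\]

Integrate over $|u|\le r+1$ and compare with \eqref{eq:mass}. It follows that, with positive probability in the limit, $F-Af$ has $L^2$-norm at most $C$ on this ball. On that event, the interior estimate for the Helmholtz equation gives
\[
\|F/A-f\|_{C^1(|u|\le r)}\le C/A .
\]
The constant is independent of $J$ and of the sequence. On the other hand, \eqref{eq:levels} and \eqref{eq:cov} show that
\begin{equation}\label{eq:gain}
A\ge(\vol\X)^{-1/2}\sum_{j=j_0}^J\frac1{j\log j}.
\end{equation}
The degrees $k_j$ were chosen so that this series diverges while the one in \eqref{eq:cost} converges. We fix $J$ so large that $C/A<\eps_0$.

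The condition \eqref{eq:main} is open. By the portmanteau theorem, its probability has a positive lower limit along our subsequence. Every sequence of pairs $(T,c)$ has such a subsequence, so the probability is bounded below for all large $T$ and all $c$ as in the statement. This proves Theorem \ref{thm:main}. \qed

\section{Nodal domains of the Eisenstein series}

It remains to prove Theorem \ref{thm:nodal} and Corollary \ref{cor:top}. We normalize $E_T$ so that $\|c\|=1$. By Lemma \ref{lem:examples}, Theorem \ref{thm:main} applies. Choose the cube $\Omega$ so that a neighborhood of it maps injectively into $U$.

Take $f(u)=\int e^{i\xi\cdot u}d\sigma(\xi)$, which is a multiple of $|u|^{1-n/2}J_{n/2-1}(|u|)$. It equals $1$ at the origin, and takes a value $-\eps_0\in(-1,0)$ on some sphere $|u|=r$. If $z$ satisfies \eqref{eq:main}, then $E_T$ is positive at $z$ and negative on the Euclidean sphere of radius $ry/T$ about $z$. The nodal domain of $z$ thus lies in $U$ and has volume $O(T^{-n})$. These domains cover a set of measure at least $p$, so there are $\gg T^n$ of them.

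In the other direction, $\rho^2+T^2$ is the first Dirichlet eigenvalue of each nodal domain contained in $U$. By the Faber--Krahn inequality, such a domain has volume $\gg_UT^{-n}$. This proves Theorem \ref{thm:nodal}.

Finally, let $\Sigma\subset\R^n$ be a closed connected smooth hypersurface. There is a real solution $f$ of the Helmholtz equation on $\R^n$ whose zero set has a component that is isotopic to $\Sigma$ and on which $\nabla f\ne0$. This is due to Enciso and Peralta-Salas \cite{EPS}; see also Canzani and Sarnak \cite{CS}. (One makes $\Sigma$ analytic and dilates it so that its interior has first Dirichlet eigenvalue $1$. The ground state continues across $\Sigma$, and can be approximated by solutions on all of $\R^n$.) Such a component persists, up to isotopy, under perturbations that are small in $C^1$. By Theorem \ref{thm:main}, every point in a set of measure $\gg1$ is then the center of a ball of radius $O(1/T)$ that contains a nodal component of the required type. We can select $\gg T^n$ disjoint balls among these, and Corollary \ref{cor:top} follows. \qed

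\begin{thebibliography}{GRS13}

\bibitem[Ber77]{Berry} M. V. Berry, \emph{Regular and irregular semiclassical wavefunctions}, J. Phys. A \textbf{10} (1977), 2083--2091.

\bibitem[BS02]{BS} E. Bogomolny and C. Schmit, \emph{Percolation model for nodal domains of chaotic wave functions}, Phys. Rev. Lett. \textbf{88} (2002), 114102.

\bibitem[Bou14]{Bourgain} J. Bourgain, \emph{On toral eigenfunctions and the random wave model}, Israel J. Math. \textbf{201} (2014), 611--630.

\bibitem[CS19]{CS} Y. Canzani and P. Sarnak, \emph{Topology and nesting of the zero set components of monochromatic random waves}, Comm. Pure Appl. Math. \textbf{72} (2019), 343--374.

\bibitem[Col90]{Coleman} M. D. Coleman, \emph{A zero-free region for the Hecke $L$-functions}, Mathematika \textbf{37} (1990), 287--304.

\bibitem[ES85]{ES} I. Efrat and P. Sarnak, \emph{The determinant of the Eisenstein matrix and Hilbert class fields}, Trans. Amer. Math. Soc. \textbf{290} (1985), 815--824.

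\bibitem[ESZ15]{ESZ} J. S. Ellenberg, J. Solymosi and J. Zahl, \emph{New bounds on curve tangencies and orthogonalities}, arXiv:1509.05821.

\bibitem[EGM98]{EGM} J. Elstrodt, F. Grunewald and J. Mennicke, \emph{Groups Acting on Hyperbolic Space}, Springer, 1998.

\bibitem[EP13]{EPS} A. Enciso and D. Peralta-Salas, \emph{Submanifolds that are level sets of solutions to a second-order elliptic PDE}, Adv. Math. \textbf{249} (2013), 204--249.

\bibitem[EM93]{EM} A. Eskin and C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. \textbf{71} (1993), 181--209.

\bibitem[GRS13]{GRS} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. \textbf{23} (2013), 1515--1568.

\bibitem[Gut15]{Guth} L. Guth, \emph{Polynomial partitioning for a set of varieties}, Math. Proc. Cambridge Philos. Soc. \textbf{159} (2015), 459--469.

\bibitem[Har13]{Harper} A. J. Harper, \emph{Sharp conditional bounds for moments of the Riemann zeta function}, arXiv:1305.4618.

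\bibitem[Ing16]{Ing} M. Ingremeau, \emph{Lower bounds for the number of nodal domains for sums of two distorted plane waves in non-positive curvature}, arXiv:1612.01911.

\bibitem[Iwa02]{Iwaniec} H. Iwaniec, \emph{Spectral Methods of Automorphic Forms}, 2nd ed., Amer. Math. Soc., 2002.

\bibitem[IK04]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem[JN15]{JN} D. Jakobson and F. Naud, \emph{On the nodal lines of Eisenstein series on Schottky surfaces}, arXiv:1503.06589.

\bibitem[JJ18]{JJ} S. U. Jang and J. Jung, \emph{Quantum unique ergodicity and the number of nodal domains of eigenfunctions}, J. Amer. Math. Soc. \textbf{31} (2018), 303--318.

\bibitem[JY16]{JY} J. Jung and M. P. Young, \emph{Sign changes of the Eisenstein series on the critical line}, arXiv:1606.07782.

\bibitem[JZ20]{JZ} J. Jung and S. Zelditch, \emph{Boundedness of the number of nodal domains for eigenfunctions of generic Kaluza--Klein $3$-folds}, Ann. Inst. Fourier \textbf{70} (2020), 971--1027.

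\bibitem[KKL24]{KKL} D. Kelmer, A. Kontorovich and C. Lutsko, \emph{Sign changes along geodesics of modular forms}, arXiv:2409.17248.

\bibitem[Lew77]{Lewy} H. Lewy, \emph{On the minimum number of domains in which the nodal lines of spherical harmonics divide the sphere}, Comm. Partial Differential Equations \textbf{2} (1977), 1233--1244.

\bibitem[M\"ul83]{Muller} W. M\"uller, \emph{Spectral theory for Riemannian manifolds with cusps and a related trace formula}, Math. Nachr. \textbf{111} (1983), 197--288.

\bibitem[NS09]{NS1} F. Nazarov and M. Sodin, \emph{On the number of nodal domains of random spherical harmonics}, Amer. J. Math. \textbf{131} (2009), 1337--1357.

\bibitem[NS16]{NS2} F. Nazarov and M. Sodin, \emph{Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions}, J. Math. Phys. Anal. Geom. \textbf{12} (2016), 205--278.

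\bibitem[PP17]{PP} J. Parkkonen and F. Paulin, \emph{Counting common perpendicular arcs in negative curvature}, Ergodic Theory Dynam. Systems \textbf{37} (2017), 900--938.

\bibitem[Sou08]{Sound} K. Soundararajan, \emph{Extreme values of zeta and $L$-functions}, Math. Ann. \textbf{342} (2008), 467--486.

\bibitem[Zah18]{Zahl1} J. Zahl, \emph{Counting higher order tangencies for plane curves}, arXiv:1807.06580.

\bibitem[Zah23]{Zahl2} J. Zahl, \emph{On maximal functions associated to families of curves in the plane}, arXiv:2307.05894.

\bibitem[Zen26]{Zenz} P. Zenz, \emph{Quantitative nodal domain count for Maass forms}, arXiv:2610.31857.

\end{thebibliography}
\end{document}
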